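\documentclass[11pt]{amsart}

\usepackage{a4wide}
\usepackage{amssymb}
\usepackage{mathtools}
\usepackage{enumerate}
\usepackage{esint}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\numberwithin{equation}{section}

\DeclareMathOperator*{\esssup}{ess\,sup}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\loc}{\mathrm{loc}}

\title{Universal bounds for singularities of nonlocal nonlinear heat equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider nonnegative solutions of $\partial_t u+(-\Delta_p)^s u=u^q$ for all $0<s<1<p<\infty$ and $\max\{1,p-1\}<q<p^\ast_s-1$. We prove that the only solution in $\R^n\times\R$ is zero, and that every local solution obeys a universal, scale-invariant bound near its singularities in space and time. In particular, blow-up in $\R^n$ is always of type I. The upper bound on $q$ is optimal.
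\end{abstract}

\maketitle

\section{Introduction}

Gidas--Spruck~\cite{GS81} proved that $-\Delta u=u^q$ has no positive entire solution when $1<q<(n+2)/(n-2)$, and that in this range an isolated singularity is at most of order $|x|^{-2/(q-1)}$. Serrin--Zou~\cite{SZ02} did the same for the $p$-Laplacian. The time-dependent problem took much longer. For $\partial_tu-\Delta u=u^q$, Giga--Kohn~\cite{GK87} determined the blow-up rate by a monotonicity formula, and Bidaut-V\'eron~\cite{BV98} proved a Liouville theorem for $q<n(n+2)/(n-1)^2$. Pol\'a\v{c}ik--Quittner--Souplet~\cite{PQS07b} showed that such a theorem yields universal estimates for all singularities in space and time. The whole subcritical range was reached only in 2021, by Quittner~\cite{Qui21}.

Kim--Lee~\cite{KL24} recently developed the theory of removable and isolated singularities for equations of fractional $p$-Laplace type. They proposed to apply it to singular solutions with a source $u^q$, for $q<n(p-1)/(n-sp)$. For larger $q$ the source is no longer of lower order, and an a priori bound is needed before their estimates can be used. We prove such a bound up to the Sobolev exponent, and we prove it for time-dependent solutions. This gives the analogue of Quittner's theorem for the fractional $p$-Laplacian.

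Let $n\in\mathbb{N}$ and $0<s<1<p<\infty$. Set $p^\ast_s=np/(n-sp)$ if $sp<n$ and $p^\ast_s=\infty$ otherwise. We study the equation
\begin{equation}\label{eq-main}
\partial_t u+\cL u=u^q,\qquad \cL u(x)\coloneqq 2\,\mathrm{p.v.}\int_{\R^n}\frac{|u(x)-u(y)|^{p-2}(u(x)-u(y))}{|x-y|^{n+sp}}\dd y,
\end{equation}
in the range
\begin{equation}\label{eq-range}
\max\{1,p-1\}<q<p^\ast_s-1.
\end{equation}
The equation is invariant under
\begin{equation}\label{eq-scaling}
u\mapsto R^\beta u(x_0+Rx,t_0+R^\theta t),\qquad \beta\coloneqq\frac{sp}{q-p+1},\quad \theta\coloneqq\beta(q-1).
\end{equation}
Weak solutions are defined in Section~\ref{sec-prelim}; they are locally bounded where they solve \eqref{eq-main}. Our first main result is the following estimate.

\begin{theorem}\label{thm-univ}
Assume \eqref{eq-range}. Let $\Omega\subset\R^n$ be open and let $0<T\leq\infty$. If $u\geq0$ in $\R^n\times(0,T)$ is a weak solution of \eqref{eq-main} in $\Omega\times(0,T)$, then
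\begin{equation*}
u(x,t)\leq C\left(\mathrm{dist}(x,\R^n\setminus\Omega)^{-\beta}+t^{-1/(q-1)}+(T-t)^{-1/(q-1)}\right)
\end{equation*}
for a.e.\ $(x,t)\in\Omega\times(0,T)$, where $C=C(n,s,p,q)$.
\end{theorem}

The first term is absent if $\Omega=\R^n$, and the last one if $T=\infty$. The constant does not depend on $u$ or on $\Omega$. In particular, no tail of $u$ appears, although the exterior values may be arbitrarily large and may be irregular in time. We record three special cases.

\begin{corollary}\label{cor-main}
Let $u$ be as in Theorem~\ref{thm-univ}, and let $C=C(n,s,p,q)$ be large enough.
\begin{enumerate}[(i)]
\item \textup{(Type I blow-up)} If $\Omega=\R^n$ and $T<\infty$, then $u\leq C(T-t)^{-1/(q-1)}$ for $t>T/2$.
\item \textup{(Decay)} If $\Omega=\R^n$ and $T=\infty$, then $u\leq Ct^{-1/(q-1)}$.
\item \textup{(Isolated singularity)} If $\Omega=B_1\setminus\{0\}$, then $u\leq C|x|^{-\beta}$ whenever $|x|\leq1/2$ and $|x|^\theta\leq\min\{t,T-t\}$. For a stationary solution this holds in all of $B_{1/2}\setminus\{0\}$.
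\end{enumerate}
\end{corollary}

The rate in (i) is attained by $((q-1)(T-t))^{-1/(q-1)}$. The rate in (iii) is attained by a multiple of $|x|^{-\beta}$ when $sp<n$ and $q>n(p-1)/(n-sp)$; see Del Pezzo--Quaas~\cite{DPQ23}. Our second main result is the Liouville theorem behind these estimates.

\begin{theorem}\label{thm-liou}
Assume \eqref{eq-range}. Then every nonnegative weak solution of \eqref{eq-main} in $\R^n\times\R$ vanishes identically.
\end{theorem}

Both theorems fail when $sp<n$ and $q=p^\ast_s-1$, since the extremals of the fractional Sobolev inequality are then bounded positive stationary solutions \cite{BMS16}. Theorem~\ref{thm-liou} also fails for $q=1$, as $u=e^t$ shows.

The proofs rest on an elliptic estimate. It says that $\cL u$ and $u^q$ can never cancel each other to leading order, so that the nonlinear operator $\cL u-u^q$ controls each of its two terms.

\begin{theorem}\label{thm-forced}
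Assume that $p-1<q<p^\ast_s-1$ and $(q+1)/q\leq r<\infty$. Let $g\in L^r(B_2)$, and let $u\geq0$ in $\R^n$ be a locally bounded weak solution of $\cL u=u^q+g$ in $B_2$. Then
\begin{equation*}
\|u^q\|_{L^r(B_1)}\leq C\left(1+\|g\|_{L^r(B_2)}\right),\qquad C=C(n,s,p,q,r).
\end{equation*}
\end{theorem}

We now describe the earlier work on nonlocal equations. For $p=2$, the stationary Liouville theorem is known in the whole subcritical range by moving planes and the Kelvin transform; see Chen--Li--Li~\cite{CLL17}. For $p\neq2$, nonexistence of positive supersolutions was proved in \cite{DPQ23} for $q<n(p-1)/(n-sp)$. For the fractional heat equation, nonexistence of global solutions when $q\leq1+2s/n$ goes back to Sugitani~\cite{Sug75}, and a Giga--Kohn formula for $s=1/2$ was found by Deng--Sire--Wei--Wu~\cite{DSWW21}. Guo--Ouyang--Xie~\cite{GOX26} recently proved the optimal Liouville theorem for the different operator $(\partial_t-\Delta)^s$, which has a local parabolic extension.

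We are not aware of a proof of Theorems~\ref{thm-univ} and \ref{thm-liou} in the full range \eqref{eq-range} even for the fractional heat equation, that is, for $p=2$. Quittner's argument uses the Giga--Kohn formula, and we know of no such formula for general $s$ and $p$. Our proof needs no monotonicity formula, extension or Kelvin transform. We do not treat measurable kernels or estimates up to $\partial\Omega$.

The proof has four steps.
\begin{enumerate}[(i)]
\item \emph{Stationary solutions vanish.} On each line, we dilate every component interval of every superlevel set about its own midpoint. This gives a nonnegative test function and a localized Pohozaev inequality, whose error is small because high superlevel sets have small measure. Since the test function has a sign, we may regularize by infimal convolution. We therefore avoid the condition $s>1/2-1/p$ under which a Pohozaev identity was obtained in \cite{Ort26}.

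The use of component intervals in a localized Pohozaev argument comes from OpenAI's proof of the Lane--Emden conjecture \cite{OAI26}, which was extended to fractional systems in \cite{LLZ26,MW26}. These works use Riesz potential representations, which are not available for $p\neq2$. Our deformation is a localized form of Brock's continuous Steiner symmetrization \cite{Bro00} composed with a dilation, and the sign \eqref{eq-sign} is the one that underlies \cite{CHVY19,DV23}.

\item \emph{Theorem~\ref{thm-forced}.} A rescaling argument in the spirit of \cite{PQS07a} turns (i) into a local bound. A dyadic decomposition then makes this bound linear in $g$.

\item \emph{Bounded solutions in $\R^n\times\R$ are stationary.} We apply Theorem~\ref{thm-forced} at each fixed time, with $r=2$ and $g=-\partial_tu$. It follows that a weighted energy and its flux are small compared with the dissipation $\int|\partial_tu|^2$. The energy inequality then bounds the dissipation by a universal constant, and scaling forces $\partial_tu=0$. This step replaces the monotonicity formula. The idea of using the dissipation to reduce to the elliptic theorem is already present in \cite{GK87,Qui21}.

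\item \emph{Theorem~\ref{thm-univ}.} We use the blow-up argument of \cite{PQS07b}. The new point is that the tails disappear in the limit, because a nonzero tail would act as a spatially uniform source and cause blow-up in finite time.
\end{enumerate}

Sections~\ref{sec-prelim} and \ref{sec-reg} contain the definitions and the regularity estimates. The four steps are carried out in Sections~\ref{sec-stat}, \ref{sec-forced}, \ref{sec-entire} and \ref{sec-univ}, in this order.

\section{Preliminaries}\label{sec-prelim}

\emph{From now on $n\in\mathbb{N}$, $0<s<1<p<\infty$ and $p-1<q<p^\ast_s-1$. The condition $q>1$ is imposed only in Sections~\ref{sec-entire} and \ref{sec-univ}. Unless stated otherwise, $c$ and $C$ denote positive constants depending only on $n$, $s$, $p$ and $q$.}

The inequality $q<p^\ast_s-1$ is equivalent to
\begin{equation*}
\sigma\coloneqq\beta(q+1)-n>0.
\end{equation*}

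\subsection{Functional inequalities}

We write $N=n+sp$, $J(t)=|t|^{p-2}t$ and
\begin{equation*}
k(z)=|z|^{-N},\qquad \mathrm{d}\mu=k(x-y)\dd x\dd y,\qquad Du=u(x)-u(y).
\end{equation*}
We set $[u]_G^p=\iint_{G\times G}|Du|^p\dd\mu$ and $[u]=[u]_{\R^n}$. If $B$ is a ball, then $W^{s,p}(B)$ embeds compactly into $L^m(B)$ for $1\leq m<p^\ast_s$; see \cite{DNPV12}. The space $L^{p-1}_{sp}(\R^n)$ consists of the functions with $\int|u|^{p-1}(1+|y|)^{-N}\dd y<\infty$. We also use
\begin{equation*}
T_R(u)=\int_{\R^n\setminus B_R}|u(y)|^{p-1}|y|^{-N}\dd y,\qquad \cQ_R=B_R\times(-R,R).
\end{equation*}

Let $a,b,\eta_1,\eta_2\geq0$, $\gamma\geq1$ and $\kappa=(\gamma+p-1)/p$. With $\eta=\max\{\eta_1,\eta_2\}$, we have
\begin{equation}\label{eq-alg}
J(a-b)(a^\gamma\eta_1^p-b^\gamma\eta_2^p)\geq\tfrac12\kappa^{-p}|a^\kappa-b^\kappa|^p\eta^p-C\max\{a,b\}^{\gamma+p-1}|\eta_1-\eta_2|^p.
\end{equation}
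Indeed, if $a>b$, then $a^\gamma\eta_1^p-b^\gamma\eta_2^p\geq a^{\gamma-1}(a-b)\eta^p-pa^\gamma\eta^{p-1}|\eta_1-\eta_2|$, and it remains to use Young's inequality and $a^\kappa-b^\kappa\leq\kappa a^{\kappa-1}(a-b)$. We also need the discrete Picone inequality \cite[Proposition~4.2]{BF14}: for $a,b>0$,
\begin{equation}\label{eq-picone-alg}
J(a-b)(\eta_1^pa^{1-p}-\eta_2^pb^{1-p})\leq|\eta_1-\eta_2|^p.
\end{equation}

\begin{lemma}\label{lem-sphere}
Let $\xi\in\R^n\setminus\{0\}$ and $\Lambda,r>0$. If $\tilde k$ is bounded and radial with $0\leq\tilde k\leq k$, then
\begin{equation*}
\int_{B_r}J(\xi\cdot z+\Lambda|z|^2)\tilde k(z)\dd z\leq C\Lambda|\xi|^{-1}(|\xi|+\Lambda r)^{p-1}r^{p-sp}.
\end{equation*}
\end{lemma}

\begin{proof}
The function $j(t)=\fint_{S^{n-1}}J(e_1+t)\dd e$, where $e_1$ is the first coordinate of $e$, is odd and increasing. Its derivative is bounded on $[0,1/2]$, because $p-2>-1$ and the distribution of $e_1$ has a bounded density on $[-3/4,3/4]$. Since $j(t)\leq(1+t)^{p-1}$, we get $0\leq j(t)\leq Ct(1+t)^{p-1}$ for $0\leq t\leq1/2$, and the same bound is clear for $t\geq1/2$. Thus the mean of $J(\xi\cdot z+\Lambda|z|^2)$ over the sphere $|z|=t\leq r$ lies between $0$ and $C\Lambda|\xi|^{-1}(|\xi|+\Lambda r)^{p-1}t^p$. We conclude by integrating in $t$.
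\end{proof}

\subsection{Weak solution}

We write $\cE(u,\varphi)=\iint_{\R^n\times\R^n}J(Du)D\varphi\dd\mu$.

\begin{definition}
Let $f\in L^1_\loc(\Omega)$. A function $u\in W^{s,p}_\loc(\Omega)\cap L^{p-1}_{sp}(\R^n)$ is a \emph{weak solution} of $\cL u=f$ in $\Omega$ if $\cE(u,\varphi)=\int f\varphi$ for all $\varphi\in C^\infty_c(\Omega)$.

Let $I$ be an open interval and $f\in L^1_\loc(I;L^\infty_\loc(\Omega))$. A function
\begin{equation*}
u\in L^\infty_\loc(\Omega\times I)\cap L^p_\loc(I;W^{s,p}_\loc(\Omega))\cap L^{p-1}_\loc(I;L^{p-1}_{sp}(\R^n))
\end{equation*}
is a \emph{weak solution} of $\partial_tu+\cL u=f$ in $\Omega\times I$ if for all $\varphi\in C^\infty_c(\Omega\times I)$
\begin{equation*}
-\iint u\,\partial_t\varphi\dd x\dd t+\int\cE(u,\varphi)\dd t=\iint f\varphi\dd x\dd t.
\end{equation*}
\end{definition}

By mollification, every bounded $\varphi\in W^{s,p}(\R^n)$ with compact support in $\Omega$ is admissible in the stationary equation. In the parabolic case, $\partial_tu$ belongs locally to $L^{p'}(W^{-s,p'})+L^1(L^\infty)$, where $p'=p/(p-1)$. Hence $u\in C(I;L^2_\loc(\Omega))$, and Steklov averaging justifies testing with Lipschitz functions of $u$ multiplied by cut-off functions.

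Cutting off a solution outside a ball produces a nonnegative source.

\begin{lemma}\label{lem-trunc}
Let $u\in W^{s,p}_\loc(B_R)\cap L^{p-1}_{sp}(\R^n)$ be nonnegative. Then $\cL(u\mathbf{1}_{B_R})=\cL u+H$ weakly in $B_{R/2}$, where $H\geq0$ and
\begin{equation*}
cT_R(u)-CR^{-sp}u^{p-1}\leq H\leq CT_R(u)+CR^{-sp}u^{p-1}.
\end{equation*}
\end{lemma}

\begin{proof}
We have $H(x)=2\int_{\R^n\setminus B_R}[u(x)^{p-1}-J(u(x)-u(y))]k(x-y)\dd y$, and $|x-y|$ is comparable to $|y|$ in this integral. For $a,b\geq0$, the quantity $a^{p-1}-J(a-b)$ is nonnegative and lies between $cb^{p-1}-Ca^{p-1}$ and $C(a^{p-1}+b^{p-1})$.
\end{proof}

\section{Regularity estimates}\label{sec-reg}

\subsection{Caccioppoli-type estimates}

The estimates in this subsection are standard. We include the short proofs in the form that we need.

\begin{lemma}\label{lem-cacc}
Let $u\geq0$ in $\R^n$ be a locally bounded weak solution of $\cL u=f$ in $B_{2R}$. If $\gamma\geq1$ and $\kappa=(\gamma+p-1)/p$, then
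\begin{equation}\label{eq-cacc}
[u^\kappa]_{B_R}^p\leq C(\gamma,R)\int_{B_{2R}}\left(|f|u^\gamma+u^{\gamma+p-1}+T_{2R}(u)u^\gamma\right)\mathrm{d}x.
\end{equation}
Moreover, for every nonnegative $\eta\in C^\infty_c(B_{2R})$,
\begin{equation}\label{eq-picone}
\int f\eta^p(1+u)^{1-p}\dd x\leq[\eta]^p.
\end{equation}
\end{lemma}

\begin{proof}
Test with $u^\gamma\eta^p$, where $\eta\in C^\infty_c(B_{3R/2})$ is a cut-off function equal to $1$ on $B_R$. Use \eqref{eq-alg} on $B_{2R}\times B_{2R}$, and use $J(Du)\geq-u(y)^{p-1}$ for $y\notin B_{2R}$. This gives \eqref{eq-cacc}. For \eqref{eq-picone}, test with $\eta^p(1+u)^{1-p}$ and use \eqref{eq-picone-alg}.
\end{proof}

\begin{lemma}\label{lem-par-cacc}
Let $u$ be a weak solution of $\partial_tu+\cL u=f$ in $B_R\times(t_0,t_2)$ with $f\leq A$. Let $l\in\R$, and assume that $w=(u-l)_+\leq A$ in $\R^n\times(t_0,t_2)$. Then for $\rho<R$ and $t_0<t_1<t_2$,
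\begin{equation*}
\sup_{t_1<t<t_2}\int_{B_\rho}w^2\dd x+\int_{t_1}^{t_2}[w]_{B_\rho}^p\dd t\leq C(A)\left(1+\frac1{t_1-t_0}+\frac1{(R-\rho)^{sp}}\right)|E|,
\end{equation*}
where $E=\{w>0\}\cap(B_R\times(t_0,t_2))$.
\end{lemma}

\begin{proof}
Take $\eta\in C^\infty_c(B_R)$ with $0\leq\eta\leq1$, $\eta=1$ on $B_\rho$ and $|\nabla\eta|\leq2/(R-\rho)$. We claim that
\begin{equation*}
J(Du)D(w\eta^p)\geq\tfrac12|Dw|^p\min\{\eta(x),\eta(y)\}^p-CA^p|D\eta|^p(\mathbf{1}_E(x,t)+\mathbf{1}_E(y,t)).
\end{equation*}
We may assume that $u(x)>u(y)$. If $\eta(x)\geq\eta(y)$ or $w(y)=0$, then the left-hand side is at least $|Dw|^p\eta(x)^p$. Otherwise $(y,t)\in E$ and $Du=Dw$, so \eqref{eq-alg} with $\gamma=1$ applies. Now test with $w\eta^p\zeta(t)$, where $\zeta$ increases linearly from $0$ to $1$ on $[t_0,t_1]$ and then stays equal to $1$. The lemma follows because $\int|D\eta|^pk(x-y)\dd y\leq C(R-\rho)^{-sp}$.
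\end{proof}

\begin{lemma}\label{lem-DG}
For every $A\geq1$ there is $\varepsilon>0$ with the following property. Let $u$ be a weak solution of $\partial_tu+\cL u=f\leq A$ in $\cQ_1$ with $|u|\leq A$ in $\R^n\times(-1,1)$. If $|\{u>1/8\}\cap\cQ_1|\leq\varepsilon$, then $u\leq1/4$ a.e.\ in $\cQ_{1/2}$.
\end{lemma}

\begin{proof}
Set $l_i=1/4-2^{-i-3}$, $\rho_i=1/2+2^{-i-1}$, $w_i=(u-l_i)_+$ and $Y_i=|\{u>l_i\}\cap\cQ_{\rho_i}|$. Fix $m\in(p,p^\ast_s)$ and let $a=1-p/m$. On any ball we have $\int w_i^{p+2a}\leq\|w_i\|_{L^m}^p(\int w_i^2)^a$. Hence the Sobolev inequality and Lemma~\ref{lem-par-cacc} give
\begin{equation*}
2^{-(i+4)(p+2a)}Y_{i+1}\leq\iint_{\cQ_{\rho_{i+1}}}w_i^{p+2a}\dd x\dd t\leq C(A)\left(2^{i(1+sp)}Y_i\right)^{1+a}.
\end{equation*}
Therefore $Y_i\to0$ if $Y_0$ is small enough.
\end{proof}

\subsection{Interior regularity estimates}

We use the following known results.

\begin{theorem}\label{thm-known}
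\begin{enumerate}[(a)]
\item \textup{(\cite[Theorem~3.7]{KL24}, based on \cite{Coz17})} Let $sp\leq n$ and $0<\varepsilon<sp$. If $u$ is a weak solution of $\cL u=f$ in a ball $B$, and $|f|\leq b_1|u|^{p-1}$ with $b_1\in L^{n/(sp-\varepsilon)}(B)$, then $u$ is locally H\"older continuous in $B$.
\item \textup{(\cite[Theorem~1.4]{BLS18} for $p\geq2$, \cite[Theorem~1.2]{GL24} for $p<2$)} If $u$ is a locally bounded weak solution of $\cL u=f$ with $f\in L^\infty_\loc$, then $u\in C^\alpha_\loc$ for every $\alpha<\min\{1,sp/(p-1)\}$.
\item \textup{(\cite[Theorem~1.2]{Tav24}, based on \cite{BLS21})} Let $p\geq2$ and $\alpha<\min\{1,sp/(p-1)\}$. If $u$ is a weak solution of $\partial_tu+\cL u=f$ in $\R^n\times\R$, and $u$ and $f$ are bounded, then $u(\cdot,t)$ is bounded in $C^\alpha(\R^n)$ uniformly in $t$.
\end{enumerate}
\end{theorem}

The case $n=1$ of (b) and (c) follows from the case $n=2$ by adding a variable, which changes $\cL$ only by a constant factor. We use (b) and (c) only qualitatively. What matters is that $\alpha>s$ is allowed.

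For $\rho\in(0,1)$ and bounded $w$, we define
\begin{equation*}
k_\rho(z)=(|z|^2+\rho^2)^{-N/2},\qquad \cL_\rho w(x)=2\int_{\R^n}J(w(x)-w(x+z))k_\rho(z)\dd z.
\end{equation*}
The next lemma is the familiar fact that weak solutions are viscosity solutions \cite{KKL19}, in the form that we need.

\begin{lemma}\label{lem-visc}
Let $u$ be a weak solution of $\cL u=f$ near $x_0$, with $u$ and $f$ continuous there. Let $w\leq u$ be bounded and continuous in $\R^n$, with $w(x_0)=u(x_0)$. Assume that $|w(x_0+z)-w(x_0)-\xi\cdot z|\leq\Lambda|z|^2$ for small $z$, where $\xi\neq0$. Then $\liminf_{\rho\to0}\cL_\rho w(x_0)\geq f(x_0)$.
\end{lemma}

\begin{proof}
Let $x_0=0$. In this proof, constants may depend on $\xi$ and $\Lambda$. Fix a small $r>0$. For $0\leq\delta<r^2/16$, set
\begin{equation*}
w_\delta(x)=w(0)+\delta+\xi\cdot x-(\Lambda+1)|x|^2\quad\text{in }B_r,\qquad w_\delta=w\quad\text{in }\R^n\setminus B_r.
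\end{equation*}
For $\delta>0$, the function $\varphi=(w_\delta-u)_+$ is positive at $0$ and vanishes outside $B_{\sqrt\delta}$. The monotonicity of $J$ gives
\begin{equation*}
\int f\varphi=\cE(u,\varphi)\leq\cE(w_\delta,\varphi)=\lim_{\rho\to0}\int\varphi\,\cL_\rho w_\delta.
\end{equation*}
By Lemma~\ref{lem-sphere}, the region $|z|<r/2$ contributes at most $Cr^{p-sp}$ to $\cL_\rho w_\delta$ on $B_{\sqrt\delta}$. We divide by $\int\varphi$, let $\delta\to0$, and apply Lemma~\ref{lem-sphere} again to the region $r/2<|z|<r$. This yields
\begin{equation*}
f(0)\leq Cr^{p-sp}+2\int_{|z|>r}J(w(0)-w(z))k(z)\dd z.
\end{equation*}
By the same lemma, the region $|z|<r$ contributes at least $-Cr^{p-sp}$ to $\cL_\rho w(0)$. Hence $\liminf_{\rho\to0}\cL_\rho w(0)\geq f(0)-Cr^{p-sp}$, and we let $r\to0$.
\end{proof}

\section{Stationary solutions}\label{sec-stat}

In this section we carry out step (i).

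\begin{proposition}\label{prop-stat}
Let $u\geq0$ be a weak solution of $\cL u=u^q$ in $\R^n$ such that $\sup_x\int_{B_1(x)}u^{q+1}<\infty$. Then $u=0$.
\end{proposition}

We fix $\phi\in C^\infty_c(B_1)$ with $0\leq\phi\leq1$ and $\phi=1$ on $B_{1/2}$, and we set
\begin{equation*}
E_\phi(v)=2\iint(Dv)_+^p\,\phi(x)\dd\mu.
\end{equation*}
The main tool is a localized Pohozaev inequality for supersolutions.

\begin{lemma}\label{lem-poho}
Let $v\geq0$ be a Lipschitz function that vanishes outside $B_3$. Let $g\geq0$ be continuous on $[0,\infty)$ and set $G(t)=\int_0^tg$. Assume that there is $C_0$ such that, at a.e.\ point where $\nab<br>la v\neq0$,
\begin{equation}\label{eq-super}
\inf_{0<\rho<1}|\nabla v|\,\cL_\rho v\geq-C_0\quad\text{and}\quad\liminf_{\rho\to0}\cL_\rho v\geq v^q\mathbf{1}_{B_2}-g(v).
\end{equation}
Then for every $M\geq1$,
\begin{equation}\label{eq-poho}
\frac1{q+1}\int\phi v^{q+1}\leq\frac{n-sp}{np}E_\phi(v)+\int\phi\,G(v)+C\mathcal{R}_M(v),
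\end{equation}
where $C$ is independent of $C_0$ and
\begin{equation*}
\mathcal{R}_M(v)=\iint|Dv|^p\min\{|x-y|,1\}\dd\mu+|\{v>M\}|^{\frac1n}\left([v]^p+\int v^{q+1}\right)+[\min\{v,M\}]^p+M^{q+1}.
\end{equation*}
\end{lemma}

\begin{proof}
\emph{Step 1: the test functions.} Fix $e\in S^{n-1}$. If $\partial_ev(x)$ exists and is nonzero, then $x$ is an endpoint of exactly one component of $\{v>v(x)\}\cap(x+\R e)$. Let $V(x)$ be the integral of $\phi$ over the half of this interval that is adjacent to $x$, and set $\psi_e(x)=V(x)|\partial_ev(x)|$. At all other points set $\psi_e(x)=0$. Then $\psi_e(x)$ is jointly measurable in $(x,e)$, and $0\leq\psi_e\leq2|\nabla v|$ a.e.

Let $L$ be a line parallel to $e$. For a.e.\ $t>0$, the set $\{v=t\}\cap L$ is finite, and $\partial_ev$ exists and is nonzero at each of its points. For such $t$, the set $\{v>t\}\cap L$ is a finite union of open intervals with disjoint closures, and $\{v=t\}\cap L$ is the set of their endpoints. The area formula gives, for bounded Borel $F$,
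\begin{equation}\label{eq-area}
\int_L\psi_eF=\int_0^\infty\sum_{x\in\{v=t\}\cap L}V(x)F(x)\dd t.
\end{equation}
The values of $V$ at the two endpoints of an interval add up to the integral of $\phi$ over it. Hence
\begin{equation}\label{eq-G}
\int\psi_e\,g(v)=\int\phi\,G(v).
\end{equation}
For $0<t<v(x)$, let $\ell_e(x,t)$ be the length of the component of $\{v>t\}\cap(x+\R e)$ that contains $x$. An interval of length less than $1$ that meets $B_1$ has both endpoints in $B_2$. Thus \eqref{eq-area} also gives
\begin{equation}\label{eq-source}
\int_{B_2}\psi_ev^q\geq\int\phi(x)\int_0^{v(x)}t^q(1-\ell_e(x,t))\dd t\dd x.
\end{equation}
By polar coordinates about $x$ and Jensen's inequality,
\begin{equation}\label{eq-length}
\fint_{S^{n-1}}\ell_e(x,t)\dd e\leq C|\{v>t\}|^{1/n}.
\end{equation}

\emph{Step 2: a pair of lines.} Since $k_\rho$ is integrable and even,
\begin{equation}\label{eq-sym}
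\int\psi_e\,\cL_\rho v=2\iint(Dv)_+^{p-1}(\psi_e(x)-\psi_e(y))k_\rho(x-y)\dd x\dd y.
\end{equation}
Write $x=x'+\xi e$ and $y=y'+\zeta e$ with $x',y'\perp e$, and fix $x'$ and $y'$. (If $n=1$, then $x'=y'=0$.) Set $z=x-y$ and $K(\xi-\zeta)=k_\rho(z)$. The function $K$ is even and decreasing on $(0,\infty)$, and $|z||K'(\xi-\zeta)|\leq NK(\xi-\zeta)$. Let $\phi_1$ and $\phi_2$ be the restrictions of $\phi$ to the two lines, and let
\begin{equation*}
A_t=\{\xi:v(x'+\xi e)>t\},\qquad A'_\tau=\{\zeta:v(y'+\zeta e)>\tau\}.
\end{equation*}
We use \eqref{eq-area} on each line, together with the identity $(a-b)_+^{p-1}=(p-1)\int_b^a(a-\tau)^{p-2}\dd\tau=(p-1)\int_b^a(t-b)^{p-2}\dd t$ for $a>b$. The integral in $(\xi,\zeta)$ in \eqref{eq-sym} becomes
\begin{equation}\label{eq-layer}
(p-1)\iint_{0<\tau<t}(t-\tau)^{p-2}\sum_I\mathcal{D}(I,A'_\tau)\dd\tau\dd t,
\end{equation}
where $I$ runs over the components of $A_t$ and
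\begin{equation*}
\mathcal{D}(I,A')=\sum_{\xi\in\partial I}V(\xi)\int_{\R\setminus A'}K(\xi-\zeta)\dd\zeta-\sum_{\zeta\in\partial A'}V(\zeta)P(\zeta),\qquad P(\zeta)=\int_IK(\xi-\zeta)\dd\xi.
\end{equation*}

Let $I=(a,b)$ have midpoint $m$, and set $X_i(\xi)=\int_m^\xi\phi_i$. Then $V(b)=X_1(b)$ and $V(a)=-X_1(a)$. Hence the first sum in $\mathcal{D}$ equals
\begin{equation*}
\int_I\int_{\R\setminus A'}\left(\phi_1(\xi)K(\xi-\zeta)+X_1(\xi)K'(\xi-\zeta)\right)\mathrm{d}\zeta\dd\xi.
\end{equation*}
Next let $(a',b')$ be a component of $A'$ with midpoint $m'$. Then $V(b')=X_2(b')-X_2(m')$ and $V(a')=X_2(m')-X_2(a')$. The function $P$ is symmetric about $m$ and decreases away from $m$, while $X_2$ is nondecreasing and vanishes at $m$. Thus both factors in the following product have the sign of $m'-m$:
\begin{equation}\label{eq-sign}
X_2(m')\left(P(a')-P(b')\right)\geq0.
\end{equation}
It follows that $V(a')P(a')+V(b')P(b')\geq\int_{a'}^{b'}(X_2P)'$. Since $X_2P$ vanishes at infinity, the second sum in $\mathcal{D}$ is at least $-\int_{\R\setminus A'}(X_2P)'$. Therefore
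\begin{equation*}
\mathcal{D}(I,A')\leq\int_I\int_{\R\setminus A'}\left((\phi_1(\xi)+\phi_2(\zeta))K(\xi-\zeta)+(X_1(\xi)-X_2(\zeta))K'(\xi-\zeta)\right)\mathrm{d}\zeta\dd\xi.
\end{equation*}
For $\xi\in I$, we have
\begin{equation*}
|X_1(\xi)-X_2(\zeta)-\phi(x)(\xi-\zeta)|=\left|\int_m^\xi(\phi_1-\phi_2)+\int_\zeta^\xi(\phi_2-\phi(x))\right|\leq C|z|\left(|I|+\min\{|z|,1\}\right).
\end{equation*}
Thus the last integrand is at most
\begin{equation}\label{eq-integrand}
\phi(x)\left(2k_\rho(z)+(z\cdot e)\partial_ek_\rho(z)\right)+C\left(\ell_e(x,t)+\min\{|z|,1\}\right)k(z).
\end{equation}

\emph{Step 3: averaging.} We insert \eqref{eq-integrand} into \eqref{eq-layer} and integrate in $x'$ and $y'$. For fixed $x$ and $y$, the levels range over $v(y)\leq\tau<t<v(x)$, and the integral of $(p-1)(t-\tau)^{p-2}$ over this set is $(Dv)_+^p/p$. If we also require $t\leq M$, it is $(D\min\{v,M\})_+^p/p$.

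Now we average over $e$. The first bracket in \eqref{eq-integrand} becomes $2k_\rho+z\cdot\nabla k_\rho/n$. This is bounded in absolute value by $Ck$ and tends to $(n-sp)k/n$ as $\rho\to0$. By \eqref{eq-length}, the mean of $\ell_e$ is at most $C$ for $t\leq M$ and at most $C|\{v>M\}|^{1/n}$ for $t>M$. Hence
\begin{equation*}
\limsup_{\rho\to0}\fint_{S^{n-1}}\int\psi_e\,\cL_\rho v\dd x\dd e\leq\frac{n-sp}{np}E_\phi(v)+C\mathcal{R}_M(v).
\end{equation*}
On the other hand, $\psi_e\cL_\rho v$ is supported in $\overline B_3$ and is bounded below uniformly in $\rho$ by \eqref{eq-super}. Fatou's lemma, \eqref{eq-super} and \eqref{eq-G}--\eqref{eq-length} show that the left-hand side is at least $\frac1{q+1}\int\phi v^{q+1}-\int\phi\,G(v)-C\mathcal{R}_M(v)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-stat}]
We have $u^{q-p+1}\in L^{(q+1)/(q+1-p)}_\loc$ and $(q+1)/(q+1-p)>n/(sp)$. So $u$ is continuous, by Theorem~\ref{thm-known}(a) if $sp\leq n$ and by the Morrey embedding if $sp>n$. By Theorem~\ref{thm-known}(b), $u\in C^\alpha_\loc$ for some $\alpha\in(s,1)$. Set
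\begin{equation*}
S=1+\sup_x\int_{B_1(x)}u^{q+1}.
\end{equation*}
We write $o(S)$ for any quantity that is at most $\delta S+C_\delta$ for every $\delta>0$, with $C_\delta$ independent of $u$. An example is $CS^a$ with $a<1$.

\emph{Step 1: basic bounds.} H\"older's inequality gives $T_1(u)\leq CS^{(p-1)/(q+1)}$. We use \eqref{eq-cacc} with $\gamma=1$, then \eqref{eq-picone}, and then Lemma~\ref{lem-par-cacc} for the time-independent function $-u$ with $l=-M$. For $M\geq1$, these give
\begin{equation}\label{eq-basic}
[u]_{B_4}^p\leq CS,\qquad|\{u>M\}\cap B_4|\leq CM^{p-1-q},\qquad[\min\{u,M\}]_{B_4}\leq C(M).
\end{equation}

\emph{Step 2: cut-off.} Fix $\gamma>2$ so large that $\gamma(p-1)>sp$ and $p+(N+p)/\gamma<q+1$. Define
\begin{equation*}
\Phi(x)=\left(\frac{(3-|x|)_+}{|x|-2}\right)^\gamma\quad\text{for }|x|>2,\qquad\Phi=\infty\quad\text{on }\overline B_2,\qquad v=\min\{u,\Phi\}.
\end{equation*}
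Then $v=u$ on $B_2$ and $v=0$ outside $B_3$. The function $\min\{\Phi,t\}$ has Lipschitz constant at most $C(1+t)^{1+1/\gamma}$. Hence, if $v(x)>v(y)$, then
\begin{equation*}
Dv\leq\min\left\{v(x),\ |Du|+C(1+v(x))^{1+1/\gamma}|x-y|\right\}.
\end{equation*}
The same holds with $u$ and $v$ replaced by $\min\{u,M\}$ and $\min\{v,M\}$. So \eqref{eq-basic} gives $[v]^p\leq CS$ and $[\min\{v,M\}]\leq C(M)$. The first term of $\mathcal{R}_M(v)$ is at most $\delta[v]^p+C_\delta\int v^p$ for every $\delta>0$. Therefore
\begin{equation}\label{eq-R}
\mathcal{R}_M(v)\leq CM^{(p-1-q)/n}S+C(M)+o(S).
\end{equation}

\emph{Step 3: regularization.} Let $\bar u=\chi u$, where $\chi\in C^\infty_c(\R^n)$, $0\leq\chi\leq1$ and $\chi=1$ on $B_4$. Set
\begin{equation*}
u_\varepsilon(x)=\min_y\left\{\bar u(y)+|x-y|^2/\varepsilon\right\},\qquad v_\varepsilon=\min\{u_\varepsilon,\Phi\}.
\end{equation*}
The function $u_\varepsilon$ is Lipschitz and semiconcave, so it is twice differentiable a.e. The functions $v_\varepsilon$ are Lipschitz, satisfy $0\leq v_\varepsilon\leq v$, are bounded in $C^\alpha(\R^n)$, and converge uniformly to $v$. We claim that for small $\varepsilon$ they satisfy \eqref{eq-super} with
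\begin{equation*}
g(t)=C(1+t)^{N/\gamma}\left((1+t)^{p-1}+\int v^{p-1}\right).
\end{equation*}
Let $x$ be a point where $u_\varepsilon$ is twice differentiable and $\nabla v_\varepsilon(x)$ exists and is nonzero. Then $x\in B_3$.

Suppose first that $v_\varepsilon(x)=u_\varepsilon(x)$. Since $v_\varepsilon\leq u_\varepsilon$, we have $\nabla v_\varepsilon(x)=\nabla u_\varepsilon(x)$ and $\cL_\rho v_\varepsilon(x)\geq\cL_\rho u_\varepsilon(x)$. The first condition in \eqref{eq-super} follows from Lemma~\ref{lem-sphere} with $\Lambda=1/\varepsilon$ and $r=1$. Let $x^\ast$ attain the minimum in the definition of $u_\varepsilon(x)$. Then $|x-x^\ast|^2/\varepsilon\leq\bar u(x)-\bar u(x^\ast)$, which tends to $0$ uniformly in $x$. So $x^\ast\in B_4$ for small $\varepsilon$, and the function $u_\varepsilon(\cdot+x-x^\ast)-|x-x^\ast|^2/\varepsilon$ touches $u$ from below at $x^\ast$. By Lemma~\ref{lem-visc},
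\begin{equation*}
\liminf_{\rho\to0}\cL_\rho u_\varepsilon(x)\geq u(x^\ast)^q\geq u_\varepsilon(x)^q-1
\end{equation*}
for small $\varepsilon$, which gives the second condition.

Suppose next that $v_\varepsilon(x)=\Phi(x)$, so that $2<|x|<3$. Let $d=\min\{|x|-2,3-|x|\}$. Then $|\nabla\Phi(x)|$ is comparable to $\Phi(x)/d$, and $|\nabla^2\Phi|\leq C\Phi(x)/d^2$ in $B_{d/2}(x)$. Since $v_\varepsilon\leq\Phi$, Lemma~\ref{lem-sphere} gives, for every $\rho$,
\begin{equation*}
\cL_\rho v_\varepsilon(x)\geq-C\Phi(x)^{p-1}d^{-sp}-2\int_{|z|>d/2}v(x+z)^{p-1}k(z)\dd z.
\end{equation*}
If $|x|\leq11/4$, then $d^{-1}\leq C(1+\Phi(x))^{1/\gamma}$. If $|x|>11/4$, then $\Phi(x)\leq Cd^\gamma$, and $v(x+z)\leq C|z|^\gamma$ for $d/2<|z|<1/4$. In both cases the right-hand side is at least $-g(\Phi(x))$. This proves the claim.

\emph{Step 4: conclusion.} We apply Lemma~\ref{lem-poho} to $v_\varepsilon$ and let $\varepsilon\to0$. Since $\alpha>s$, all the double integrals converge by dominated convergence, and $|\{v_\varepsilon>M\}|\leq|\{v>M\}|$. Hence \eqref{eq-poho} holds for $v$. By H\"older's inequality, $\int\phi\,G(v)\leq CS^{(p+N/\gamma)/(q+1)}=o(S)$. Taking $M$ large in \eqref{eq-R}, we obtain
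\begin{equation*}
\frac1{q+1}\int\phi u^{q+1}\leq\frac{n-sp}{np}E_\phi(v)+o(S).
\end{equation*}
Next, $\cE(v,\phi v)=E_\phi(v)+2\iint(Dv)_+^{p-1}v(y)D\phi\dd\mu$, and the last integral is at most $C[v]^{p-1}\|v\|_{L^p}=o(S)$ in absolute value. Since $v=u$ on $B_2$ and $0\leq v\leq u$, we also have
\begin{equation*}
\cE(v,\phi v)\leq\cE(u,\phi u)+C\int_{B_1}u\left(u^{p-1}+T_1(u)\right)\leq\int\phi u^{q+1}+o(S).
\end{equation*}
Thus $E_\phi(v)\leq\int\phi u^{q+1}+o(S)$. Since $\frac1{q+1}>\frac{(n-sp)_+}{np}$, we conclude that $\int_{B_{1/2}}u^{q+1}\leq o(S)$.

The same bound holds for all translates of $u$. Hence $S\leq C\delta S+C_\delta$ for every $\delta>0$, and so $S\leq C$. Applying this to $R^\beta u(Rx)$ gives $\int_{B_R}u^{q+1}\leq CR^{-\sigma}$. We let $R\to\infty$.
\end{proof}

\section{Equations with a forcing term}\label{sec-forced}

Here we prove Theorem~\ref{thm-forced}. Constants may also depend on $r$. We set
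\begin{equation*}
\nu\coloneqq\beta qr-n\geq\sigma>0.
\end{equation*}

\begin{lemma}\label{lem-unit}
Under the assumptions of Theorem~\ref{thm-forced}, if $\int_{B_2}|g|^r\leq1$, then $\int_{B_1}u^{qr}\leq C$.
\end{lemma}

\begin{proof}
Suppose that there are $u_j$ and $g_j$ as in the statement with $\int_{B_1}u_j^{qr}\to\infty$.

\emph{Step 1: rescaling.} For $x\in B_{3/2}$, let $\rho_j(x)$ be the largest $\rho\leq1/4$ such that $\rho^\nu\int_{B_\rho(x)}u_j^{qr}\leq1$. For each $j$ this function is bounded away from zero, and a covering argument shows that $\inf_{B_1}\rho_j\to0$. Choose $x_j$ at which $(3/2-|x|)/\rho_j(x)$ is at least half of its supremum. Set $\lambda_j=\rho_j(x_j)$ and $R_j=(3/2-|x_j|)/(2\lambda_j)$. Then $R_j\to\infty$ and $\lambda_j\to0$, and $\rho_j\geq\lambda_j/4$ on $B_{R_j\lambda_j}(x_j)$.

The function $U_j(x)=\lambda_j^\beta u_j(x_j+\lambda_jx)$ solves $\cL U_j=U_j^q+G_j$ in $B_{R_j}$, where $\int_{B_{R_j}}|G_j|^r\leq\lambda_j^\nu\to0$. For large $j$, the function $V_j=U_j\mathbf{1}_{B_{R_j}}$ satisfies
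\begin{equation}\label{eq-normal}
\int_{B_1}V_j^{qr}=1,\qquad\sup_{x\in\R^n}\int_{B_1(x)}V_j^{qr}\leq C.
\end{equation}
By Lemma~\ref{lem-trunc}, $\cL V_j=V_j^q+G_j+H_j$ in $B_{R_j/2}$.

\emph{Step 2: the tails vanish.} Let $T_j=T_{R_j}(U_j)$ and fix $R\geq1$. We use \eqref{eq-picone} with a cut-off function $\eta$ that equals $1$ on $B_R$ and has $[\eta]^p\leq CR^{n-sp}$. The lower bound for $H_j$ gives
\begin{equation*}
cT_j\int_{B_R}(1+V_j)^{1-p}\leq CR^{n-sp}+CR^nR_j^{-sp}+\int_{B_{2R}}|G_j|.
\end{equation*}
By \eqref{eq-normal}, $V_j\leq C$ on half of $B_R$, so the integral on the left is at least $cR^n$. Hence $\limsup_jT_j\leq CR^{-sp}$. Since $R$ is arbitrary, $T_j\to0$. It follows that $H_j\to0$ in $L^r_\loc(\R^n)$ and that $\cL V_j$ is bounded in $L^r_\loc(\R^n)$.

\emph{Step 3: compactness.} We apply \eqref{eq-cacc} with $\gamma=1$ and with $\gamma=q(r-1)\geq1$. In both cases the right-hand side is bounded by \eqref{eq-normal}, because $\gamma r'\leq qr$ and $\gamma+p-1<qr$. Hence $V_j$ and $V_j^\kappa$ are bounded in $W^{s,p}_\loc(\R^n)$, where $\kappa=(qr-q+p-1)/p$. The condition $\nu>0$ is equivalent to $qr/\kappa<p^\ast_s$. Thus a subsequence of $V_j$ converges a.e.\ and in $L^{qr}_\loc$ to a function $U\in W^{s,p}_\loc(\R^n)$ that satisfies \eqref{eq-normal}.

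For each $R$, the functions $J(DV_j)$ are bounded in $L^{p'}(B_R\times B_R,\mu)$ and converge a.e., so they converge weakly. Also, $T_R(V_j)\leq CR^{-sp}$ by \eqref{eq-normal}. Hence $\cL U=U^q$ in $\R^n$. Since $qr\geq q+1$ and $U\neq0$, this contradicts Proposition~\ref{prop-stat}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-forced}]
Fix a dyadic number $\ell_0$ with $1/20<\sqrt n\,\ell_0\leq1/10$. We consider dyadic cubes $Q\subset B_2$ with side length $\ell(Q)\leq\ell_0$. Given $\varepsilon>0$, call such a cube \emph{heavy} if $\ell(Q)^\nu\int_Q|g|^r>\varepsilon$. There are finitely many heavy cubes. Each of them contains a minimal one, and the minimal ones are disjoint. Summing a geometric series over the ancestors of each minimal cube, we get
\begin{equation}\label{eq-heavy}
\sum_{Q\text{ heavy}}\ell(Q)^{-\nu}\leq C\sum_{Q\text{ minimal heavy}}\ell(Q)^{-\nu}\leq\frac C\varepsilon\int_{B_2}|g|^r.
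\end{equation}

If $Q$ meets $B_1$, let $B_Q$ be the concentric ball of radius $\sqrt n\,\ell(Q)$. Call $Q$ \emph{good} if no heavy cube of the same size meets $2B_Q$. We fix $\varepsilon$, depending only on $n$ and $\nu$, so small that $(\sqrt n\,\ell(Q))^\nu\int_{2B_Q}|g|^r\leq1$ for every good $Q$. By Lemma~\ref{lem-unit} and scaling, every good cube satisfies $\int_Qu^{qr}\leq C\ell(Q)^{-\nu}$.

All sufficiently small cubes that meet $B_1$ are good, so the maximal good cubes cover $B_1$. A maximal good cube either has side length $\ell_0$, or its parent lies within distance $C\ell(Q)$ of a heavy cube of side length $2\ell(Q)$. Each heavy cube occurs in this way at most $C$ times. By \eqref{eq-heavy}, $\int_{B_1}u^{qr}\leq C+C\int_{B_2}|g|^r$.
\end{proof}

\section{Bounded entire solutions}\label{sec-entire}

We now assume \eqref{eq-range} and prove Theorem~\ref{thm-liou} for bounded solutions.

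\begin{proposition}\label{prop-bounded}
Every bounded nonnegative weak solution of \eqref{eq-main} in $\R^n\times\R$ is zero.
\end{proposition}

We work with the weight $\omega(x)=(1+|x|^2)^{-N/2}$. In this section we write
\begin{equation*}
\|f\|_m^m=\int|f|^m\omega\dd x,\qquad\bar f=\frac{f(x)+f(y)}2,\qquad E(u)=\iint|Du|^p\bar\omega\dd\mu,\qquad\delta_hu=u(\cdot+h)-u.
\end{equation*}
The weight is integrable, $\omega(y)\leq C\omega(x)$ for $|x-y|\leq3$, and
\begin{equation}\label{eq-weight}
|D\omega|\leq C\bar\omega\min\{|x-y|,1\},\qquad\int_{|y-x|>1}\bar\omega\,k(x-y)\dd y\leq C\omega(x).
\end{equation}
If $u$ and $\varphi$ are bounded and $E(u)+E(\varphi)<\infty$, then
\begin{equation}\label{eq-split}
\cE(u,\omega\varphi)=\iint J(Du)D\varphi\,\bar\omega\dd\mu+\iint J(Du)\bar\varphi\,D\omega\dd\mu,
\end{equation}
and both integrals converge absolutely. Such functions $\omega\varphi$ are admissible test functions below. To see this, replace $\omega$ by $\omega\chi(\cdot/R)$ with a cut-off function $\chi$. The differences of this function are still bounded by $C\bar\omega\min\{|x-y|,1\}$, so we may let $R\to\infty$.

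By symmetry, the last integral in \eqref{eq-split} equals $\int\varphi\,\cC u\,\omega\dd x$, where
\begin{equation*}
\cC u(x)=\frac1{\omega(x)}\int J(Du)D\omega\,k(x-y)\dd y.
\end{equation*}
This term is the flux of energy across the weight. Let $m=2p-2$. We use Minkowski's inequality for $|x-y|\leq1$, and the Cauchy--Schwarz inequality with \eqref{eq-weight} for $|x-y|>1$. This gives
\begin{equation*}
\|\cC u\|_2\leq C\|u\|_m^{p-1}+C\int_{|z|\leq1}\|\delta_zu\|_m^{p-1}|z|^{1-N}\dd z.
\end{equation*}
If $p\leq2$, then $m\leq p$, and H\"older's inequality yields
\begin{equation}\label{eq-flux-sub}
\|\cC u\|_2^2\leq C\left(1+\|u\|_p^p+E(u)\right).
\end{equation}
If $p>2$, then the energy does not control the flux. In this case we use $s(p-1)+1>sp$ to get
\begin{equation}\label{eq-flux-super}
\|\cC u\|_2\leq C\left(\|u\|_m+X(u)\right)^{p-1},\qquad X(u)\coloneqq\sup_{0<|z|\leq1}|z|^{-s}\|\delta_zu\|_m.
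\end{equation}
We estimate $X(u)$ by the difference quotient method of Brasco--Lindgren--Schikorra~\cite{BLS18}. The exponent $m$ is chosen to match data in $L^2$.

\begin{lemma}\label{lem-flux}
Let $p>2$. Let $u$ be a bounded weak solution of $\cL u=f$ in $\R^n$ such that $E(u)$, $X(u)$ and $\|f\|_2$ are finite. Then for every $\delta>0$,
\begin{equation*}
X(u)^{p-1}\leq\delta\|f\|_2+C_\delta\|u\|_m^{p-1}.
\end{equation*}
\end{lemma}

\begin{proof}
Write $X=X(u)$ and $Z=X+\|u\|_m+\|f\|_2^{1/(p-1)}$. Fix $0<|h|\leq1/2$ and set $u_h=u(\cdot+h)$ and $w=\delta_hu$. Let
\begin{equation*}
A=J(Du_h)-J(Du),\qquad\Sigma=|Du_h|+|Du|,\qquad W=|w(x)|+|w(y)|.
\end{equation*}
Both $A$ and $D(J(w))$ have the sign of $Dw$. Their absolute values are comparable to $\Sigma^{p-2}|Dw|$ and $W^{p-2}|Dw|$, respectively. We test $\cL u_h-\cL u=\delta_hf$ with $\omega J(w)$. By \eqref{eq-split}, \eqref{eq-weight} and Young's inequality,
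\begin{equation*}
\iint\Sigma^{p-2}W^{p-2}|Dw|^2\bar\omega\dd\mu\leq C\iint\Sigma^{p-2}W^p\min\{|x-y|,1\}^2\bar\omega\dd\mu+C\|f\|_2\|w\|_m^{p-1}.
\end{equation*}
Since $\Sigma\geq|Dw|$ and $W\geq|Dw|$, the left-hand side is at least $\iint|Dw|^m\bar\omega\dd\mu$. By H\"older's inequality with exponents $m/(p-2)$ and $m/p$, the first term on the right is at most
\begin{equation*}
C\|w\|_m^p\left(\int_{|z|\leq1}\|\delta_zu\|_m^{p-2}|z|^{2-N}\dd z+\|u\|_m^{p-2}\right)\leq C\|w\|_m^pZ^{p-2},
\end{equation*}
where we used $s(p-2)+2>sp$. Since $\|w\|_m\leq|h|^sZ$, we arrive at
\begin{equation*}
\iint|Dw|^m\bar\omega\dd\mu\leq C|h|^{s(p-1)}Z^m.
\end{equation*}
Averaging the inequality $\|\delta_hw\|_m\leq\|\delta_zw\|_m+C\|\delta_{h-z}w\|_m$ over $|z|\leq|h|$ gives
\begin{equation*}
\|\delta_hw\|_m^m\leq C|h|^{sp}\iint|Dw|^m\bar\omega\dd\mu\leq C|h|^{s(m+1)}Z^m.
\end{equation*}
Now $2\delta_hu=\delta_{2h}u-\delta_hw$. Hence, for $|h|\leq h_0\leq1/2$,
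\begin{equation*}
|h|^{-s}\|\delta_hu\|_m\leq2^{s-1}X+Ch_0^{s/m}Z.
\end{equation*}
For $h_0<|h|\leq1$, the left-hand side is at most $Ch_0^{-s}\|u\|_m$. As $2^{s-1}<1$, it follows that $X\leq Ch_0^{s/m}Z+Ch_0^{-s}\|u\|_m$. We conclude by taking $h_0$ small.
\end{proof}

Next we prove the weighted energy inequality.

\begin{lemma}\label{lem-energy}
Let $u$ be as in Proposition~\ref{prop-bounded}. Then
\begin{equation}\label{eq-finite}
\sup_{t_0\in\R}\int_{t_0}^{t_0+1}\left(E(u)+\|\cC u\|_2^2+\|\partial_tu\|_2^2\right)\mathrm{d}t<\infty,
\end{equation}
and $X(u(t))$ is bounded if $p>2$. Moreover, for every $t_0\in\R$,
\begin{equation}\label{eq-energy}
\int_{t_0}^{t_0+1}\|\partial_tu\|_2^2\dd t\leq C\int_{t_0-1}^{t_0+2}\left(E(u)+\|u\|_{q+1}^{q+1}+\|\cC u\|_2^2\right)\mathrm{d}t.
\end{equation}
\end{lemma}

\begin{proof}
Lemma~\ref{lem-par-cacc} with $l=0$ bounds $\int_{t_0}^{t_0+1}[u]_{B_2(x)}^p\dd t$ uniformly in $x$ and $t_0$. Integrating against $\omega(x)$ gives the bound for $E(u)$ in \eqref{eq-finite}. The bound for $\cC u$ follows from \eqref{eq-flux-sub} if $p\leq2$. If $p>2$, then $X(u(t))$ is bounded by Theorem~\ref{thm-known}(c), and we use \eqref{eq-flux-super}.

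For $\lambda\in(0,1)$, set
\begin{equation*}
u^\lambda(t)=\int_0^\infty e^{-\tau}u(t-\lambda\tau)\dd\tau,\qquad v=\partial_tu^\lambda=\frac{u-u^\lambda}\lambda.
\end{equation*}
Then $\partial_tu=v+\lambda\partial_tv$. By the monotonicity of $J$,
\begin{equation*}
\iint J(Du)Dv\,\bar\omega\dd\mu\geq\iint J(Du^\lambda)Dv\,\bar\omega\dd\mu=\frac1p\frac{\mathrm{d}}{\mathrm{d}t}E(u^\lambda).
\end{equation*}
Let $\zeta\in C^\infty_c(t_0-1,t_0+2)$ satisfy $0\leq\zeta\leq1$, $|\zeta'|\leq2$ and $\zeta=1$ on $[t_0,t_0+1]$. Testing \eqref{eq-main} with $\zeta^2\omega v$ and using \eqref{eq-split}, we obtain
\begin{equation}\label{eq-moll}
\int(\zeta^2-\lambda\zeta\zeta')\|v\|_2^2\dd t\leq\frac1p\int(\zeta^2)'E(u^\lambda)\dd t+\iint\zeta^2(u^q-\cC u)v\,\omega\dd x\dd t.
\end{equation}
We have $\lambda\zeta|\zeta'|\|v\|_2^2\leq\frac14\zeta^2\|v\|_2^2+4\|u-u^\lambda\|_2^2$. Since $u$ is bounded, \eqref{eq-moll} shows that $\int\zeta^2\|v\|_2^2\dd t$ is bounded uniformly in $\lambda$ and $t_0$. This proves \eqref{eq-finite}.

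As $\lambda\to0$, it follows that $v\to\partial_tu$ in $L^2_\loc(\R;L^2(\omega))$ and $E(u^\lambda)\to E(u)$ in $L^1_\loc(\R)$. We pass to the limit in \eqref{eq-moll}, write $u^q\partial_tu=\partial_tu^{q+1}/(q+1)$, and integrate by parts in time. Young's inequality then gives \eqref{eq-energy}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-bounded}]
By Lemma~\ref{lem-energy}, for a.e.\ $t$ the function $u(t)$ is a bounded weak solution of $\cL u=u^q-\partial_tu$ in $\R^n$, and $Y\coloneqq1+\|\partial_tu\|_2$ is finite. Since $q>1$, Theorem~\ref{thm-forced} applies with $r=2$ on every ball $B_2(x)$. We square the estimate and integrate it against $\omega(x)$. This gives
\begin{equation}\label{eq-slice}
\|u\|_{2q}^q+\|\cL u\|_2\leq CY.
\end{equation}
The exponents $2$, $p$, $q+1$ and $2p-2$ are all smaller than $2q$. So the corresponding norms of $u$ are at most $CY^{1/q}$. Testing the equation at time $t$ with $\omega u$ gives
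\begin{equation*}
E(u)\leq\|\cL u\|_2\|u\|_2+CE(u)^{1/p'}\|u\|_p.
\end{equation*}
Hence $E(u)+\|u\|_{q+1}^{q+1}\leq CY^{1+1/q}$, and $1+1/q<2$. We estimate the flux by \eqref{eq-flux-sub} if $p\leq2$. If $p>2$, we use \eqref{eq-flux-super}, Lemma~\ref{lem-flux}, \eqref{eq-slice} and $\|u\|_m^{p-1}\leq CY^{(p-1)/q}$. In both cases, for every $\delta>0$,
\begin{equation*}
E(u)+\|u\|_{q+1}^{q+1}+\|\cC u\|_2^2\leq\delta\|\partial_tu\|_2^2+C_\delta,
\end{equation*}
where $C_\delta$ does not depend on $u$ or $t$.

Let $\mathcal{N}=\sup_{t_0}\int_{t_0}^{t_0+1}\|\partial_tu\|_2^2\dd t$, which is finite by \eqref{eq-finite}. By \eqref{eq-energy}, $\mathcal{N}\leq3C\delta\mathcal{N}+3CC_\delta$. Therefore $\mathcal{N}\leq C$, with a constant independent of $u$.

The rescaled functions \eqref{eq-scaling} are again bounded solutions, so the same bound applies to them. Since $2\beta q-\theta-n=\sigma$, we obtain
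\begin{equation*}
\int_{-R^\theta}^{R^\theta}\int_{B_R}|\partial_tu|^2\dd x\dd t\leq CR^{-\sigma}.
\end{equation*}
Letting $R\to\infty$ shows that $\partial_tu=0$. By Proposition~\ref{prop-stat}, $u=0$.
\end{proof}

\section{Universal estimate}\label{sec-univ}

Theorems~\ref{thm-univ} and \ref{thm-liou} both follow from a single local statement.

\begin{proposition}\label{prop-local}
Assume \eqref{eq-range}. If $u\geq0$ in $\R^n\times(-2,2)$ is a weak solution of \eqref{eq-main} in $\cQ_2$, then $u\leq C$ a.e.\ in $\cQ_1$.
\end{proposition}

\begin{proof}
Suppose that there are such solutions $u_j$ with $\esssup_{\cQ_1}u_j\to\infty$.

\emph{Step 1: rescaling.} Let $\vartheta=\min\{1,\theta\}$. Choose $\rho_j\in[1,3/2)$ at which $(3/2-\rho)^{\beta/\vartheta}\esssup_{\cQ_\rho}u_j$ is at least half of its supremum. Set
\begin{equation*}
M_j=\esssup_{\cQ_{\rho_j}}u_j,\qquad d_j=\frac{3/2-\rho_j}2,\qquad\lambda_j=M_j^{-1/\beta},\qquad R_j=d_j\lambda_j^{-\vartheta}.
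\end{equation*}
Then $\lambda_j\to0$ and $R_j\to\infty$. Moreover, $u_j\leq AM_j$ a.e.\ in $\cQ_{\rho_j+d_j}$, where $A=2^{1+\beta/\vartheta}$. Pick a Lebesgue point $(x_j,t_j)\in\cQ_{\rho_j}$ of $u_j$ with value at least $M_j/2$, and define
\begin{equation*}
U_j(x,t)=\lambda_j^\beta u_j(x_j+\lambda_jx,t_j+\lambda_j^\theta t),\qquad V_j=U_j\mathbf{1}_{B_{R_j}}(x)\qquad\text{for }|t|<R_j.
\end{equation*}
For large $j$, we have $0\leq V_j\leq A$ and
\begin{equation}\label{eq-nondeg}
\esssup_{\cQ_{1/2}}V_j\geq1/2.
\end{equation}
Let $T_j(t)=T_{R_j}(U_j(t))$, which is locally integrable in $t$. By Lemma~\ref{lem-trunc},
\begin{equation}\label{eq-Vj}
\partial_tV_j+\cL V_j=V_j^q+H_j\quad\text{in }B_{R_j/2}\times(-R_j,R_j),
\end{equation}
where $H_j\geq0$ and $cT_j-CR_j^{-sp}\leq H_j\leq CT_j+CR_j^{-sp}$. We apply Lemma~\ref{lem-par-cacc} to $-V_j$ with $l=-A$. For every $L\geq1$, all large $j$ and all $1\leq R\leq R_j/4$, it gives
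\begin{equation}\label{eq-Vj-energy}
\int_{-L}^L[V_j]_{B_R}^p\dd t\leq C(L)R^n.
\end{equation}

\emph{Step 2: the tails vanish.} We claim that $T_j\to0$ in $L^1_\loc(\R)$. Fix a nonnegative $\eta\in C^\infty_c(B_{1/8})$ with $\int\eta=1$. Set $\eta_j=R_j^{-n}\eta(\cdot/R_j)$ and $y_j(t)=\int V_j(t)\eta_j\in[0,A]$. We have
\begin{equation*}
|\cE(V_j,\eta_j)|\leq[V_j]_{B_{R_j/4}}^{p-1}[\eta_j]+CR_j^{-sp},\qquad[\eta_j]\leq CR_j^{-n/p'-s}.
\end{equation*}
By \eqref{eq-Vj-energy}, $\cE(V_j,\eta_j)\to0$ in $L^1_\loc(\R)$. Testing \eqref{eq-Vj} with $\eta_j$ and using Jensen's inequality, we get
\begin{equation*}
y_j'\geq y_j^q+cT_j-\varepsilon_j,\qquad\text{where }\varepsilon_j\to0\text{ in }L^1_\loc(\R).
\end{equation*}
Suppose that $\int_{-L}^LT_j\dd t\geq\delta>0$ along a subsequence, and let $L'>L$. Then $y_j\geq c\delta/2$ on $[L,L']$ for large $j$. Integrating the differential inequality once more and letting $j\to\infty$ gives $A\geq(L'-L)(c\delta/2)^q$. This is false for large $L'$, and the claim follows. In particular,
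\begin{equation}\label{eq-Hj}
\int_{-L}^L\|H_j\|_{L^\infty(B_{R_j/2})}\dd t\to0\quad\text{for every }L.
\end{equation}

\emph{Step 3: the limit.} Fix $R$ and $L$. By \eqref{eq-Vj}--\eqref{eq-Hj}, the sequence $V_j$ is bounded in $L^p(-L,L;W^{s,p}(B_R))$, and $\partial_tV_j$ is bounded in $L^1(-L,L;W^{-s,p'}(B_R))$. By the Aubin--Lions--Simon lemma \cite[Corollary~4]{Sim87}, a subsequence converges in $L^p_\loc(\R^n\times\R)$ and a.e.\ to a function $U$ with $0\leq U\leq A$. As in the proof of Lemma~\ref{lem-unit}, $J(DV_j)$ converges weakly on bounded sets, and $T_R(V_j)\leq CR^{-sp}$. Hence $U$ is a weak solution of \eqref{eq-main} in $\R^n\times\R$. By Proposition~\ref{prop-bounded}, $U=0$.

Finally, for $|t|<1$, set
\begin{equation*}
W_j(x,t)=V_j(x,t)-\int_{-1}^t\|H_j(\tau)\|_{L^\infty(B_1)}\dd\tau.
\end{equation*}
Then $\partial_tW_j+\cL W_j\leq A^q$ in $\cQ_1$, and $|W_j|\leq A$ for large $j$. Since $U=0$, we have $|\{W_j>1/8\}\cap\cQ_1|\to0$. By Lemma~\ref{lem-DG}, $W_j\leq1/4$ a.e.\ in $\cQ_{1/2}$ for large $j$. Together with \eqref{eq-Hj}, this contradicts \eqref{eq-nondeg}.
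\end{proof}

\begin{proof}[Proofs of Theorems~\ref{thm-univ} and \ref{thm-liou}]
Suppose that $u\geq0$ solves \eqref{eq-main} in $B_{2R}(x_0)\times(t_0-2R^\theta,t_0+2R^\theta)$. By Proposition~\ref{prop-local} and \eqref{eq-scaling},
\begin{equation*}
u\leq CR^{-\beta}\quad\text{a.e.\ in }B_R(x_0)\times(t_0-R^\theta,t_0+R^\theta).
\end{equation*}
For Theorem~\ref{thm-univ}, let $(x_0,t_0)$ be a Lebesgue point of $u$ and take
\begin{equation*}
R=\min\left\{\tfrac12\mathrm{dist}(x_0,\R^n\setminus\Omega),\ (t_0/2)^{1/\theta},\ ((T-t_0)/2)^{1/\theta}\right\}.
\end{equation*}
The estimate follows because $\beta/\theta=1/(q-1)$. For Theorem~\ref{thm-liou}, let $R\to\infty$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BV98} M.-F. Bidaut-V\'eron, \emph{Initial blow-up for the solutions of a semilinear parabolic equation with source term}, in: \'Equations aux d\'eriv\'ees partielles et applications, Gauthier-Villars, Paris, 1998, 189--198.

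\bibitem{BF14} L. Brasco and G. Franzina, \emph{Convexity properties of Dirichlet integrals and Picone-type inequalities}, Kodai Math. J. 37 (2014), 769--799.

\bibitem{BLS18} L. Brasco, E. Lindgren and A. Schikorra, \emph{Higher H\"older regularity for the fractional $p$-Laplacian in the superquadratic case}, Adv. Math. 338 (2018), 782--846.

\bibitem{BLS21} L. Brasco, E. Lindgren and M. Str\"omqvist, \emph{Continuity of solutions to a nonlinear fractional diffusion equation}, J. Evol. Equ. 21 (2021), 4319--4381.

\bibitem{BMS16} L. Brasco, S. Mosconi and M. Squassina, \emph{Optimal decay of extremals for the fractional Sobolev inequality}, Calc. Var. Partial Differential Equations 55 (2016), Art. 23.

\bibitem{Bro00} F. Brock, \emph{Continuous rearrangement and symmetry of solutions of elliptic problems}, Proc. Indian Acad. Sci. Math. Sci. 110 (2000), 157--204.

\bibitem{CHVY19} J. A. Carrillo, S. Hittmeir, B. Volzone and Y. Yao, \emph{Nonlinear aggregation-diffusion equations: radial symmetry and long time asymptotics}, Invent. Math. 218 (2019), 889--977.

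\bibitem{CLL17} W. Chen, C. Li and Y. Li, \emph{A direct method of moving planes for the fractional Laplacian}, Adv. Math. 308 (2017), 404--437.

\bibitem{Coz17} M. Cozzi, \emph{Regularity results and Harnack inequalities for minimizers and solutions of nonlocal problems: a unified approach via fractional De Giorgi classes}, J. Funct. Anal. 272 (2017), 4762--4837.

\bibitem{DPQ23} L. M. Del Pezzo and A. Quaas, \emph{The fundamental solution of the fractional $p$-Laplacian}, preprint, 2023.

\bibitem{DV23} M. G. Delgadino and M. Vaughan, \emph{Continuous symmetrizations and uniqueness of solutions to nonlocal equations}, arXiv:2310.13221.

\bibitem{DSWW21} B. Deng, Y. Sire, J. Wei and K. Wu, \emph{Classification of blow-ups and monotonicity formula for half-Laplacian nonlinear heat equation}, Calc. Var. Partial Differential Equations 60 (2021).

\bibitem{DNPV12} E. Di Nezza, G. Palatucci and E. Valdinoci, \emph{Hitchhiker's guide to the fractional Sobolev spaces}, Bull. Sci. Math. 136 (2012), 521--573.

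\bibitem{GL24} P. Garain and E. Lindgren, \emph{Higher H\"older regularity for the fractional $p$-Laplace equation in the subquadratic case}, Math. Ann. 390 (2024), 5753--5792.

\bibitem{GS81} B. Gidas and J. Spruck, \emph{Global and local behavior of positive solutions of nonlinear elliptic equations}, Comm. Pure Appl. Math. 34 (1981), 525--598.

\bibitem{GK87} Y. Giga and R. V. Kohn, \emph{Characterizing blowup using similarity variables}, Indiana Univ. Math. J. 36 (1987), 1--40.

\bibitem{GOX26} Y. Guo, Y. Ouyang and J. Xie, \emph{An optimal Liouville theorem for the fully fractional heat equation}, arXiv:2611.26767.

\bibitem{KL24} M. Kim and S.-C. Lee, \emph{Singularities of solutions of nonlocal nonlinear equations}, arXiv:2410.13292.

\bibitem{KKL19} J. Korvenp\"a\"a, T. Kuusi and E. Lindgren, \emph{Equivalence of solutions to fractional $p$-Laplace type equations}, J. Math. Pures Appl. 132 (2019), 1--26.

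\bibitem{LLZ26} K. Li, H. Lu and Z. Zhang, \emph{The fractional H\'enon--Lane--Emden conjecture and some critical nonexistence phenomena}, arXiv:2610.22802.

\bibitem{MW26} L. Mei and J. Wei, \emph{A proof of the fractional Lane--Emden conjecture}, arXiv:2610.10188.

\bibitem{OAI26} OpenAI, \emph{The subcritical H\'enon--Lane--Emden conjecture}, preprint, September 24, 2026, \url{https://github.com/openai/math}.

\bibitem{Ort26} A. Ortega, \emph{Boundary concentration and Pohozaev identity for the fractional $p$-Laplacian}, arXiv:2611.27394.

\bibitem{PQS07a} P. Pol\'a\v{c}ik, P. Quittner and P. Souplet, \emph{Singularity and decay estimates in superlinear problems via Liouville-type theorems. I. Elliptic equations and systems}, Duke Math. J. 139 (2007), 555--579.

\bibitem{PQS07b} P. Pol\'a\v{c}ik, P. Quittner and P. Souplet, \emph{Singularity and decay estimates in superlinear problems via Liouville-type theorems. II. Parabolic equations}, Indiana Univ. Math. J. 56 (2007), 879--908.

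\bibitem{Qui21} P. Quittner, \emph{Optimal Liouville theorems for superlinear parabolic problems}, Duke Math. J. 170 (2021), 1113--1136.

\bibitem{SZ02} J. Serrin and H. Zou, \emph{Cauchy--Liouville and universal boundedness theorems for quasilinear elliptic equations and inequalities}, Acta Math. 189 (2002), 79--142.

\bibitem{Sim87} J. Simon, \emph{Compact sets in the space $L^p(0,T;B)$}, Ann. Mat. Pura Appl. 146 (1987), 65--96.

\bibitem{Sug75} S. Sugitani, \emph{On nonexistence of global solutions for some nonlinear integral equations}, Osaka J. Math. 12 (1975), 45--51.

\bibitem{Tav24} A. Tavakoli, \emph{A perturbative approach to H\"older continuity of solutions to a nonlocal $p$-parabolic equation}, J. Evol. Equ. 24 (2024).

\end{thebibliography}

\end{document}
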